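# Gap labels and the sharp arithmetic transition beyond Type I

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ge and Jitomirskaya proved that, at supercritical energies of acceleration one, an analytic one-frequency Schrödinger operator passes from singular continuous spectrum to Anderson localization exactly at $L(E)=\beta(\alpha)$. We locate the transition at acceleration two, for every analytic potential and every frequency with $\beta(\alpha)>0$. It occurs at $L(E)=\beta(\Gamma_E)$, where $\Gamma_E$ is either $\mathbb Z+\alpha\mathbb Z$ or an extension of index two determined by the labels of the gaps near $E$. The result holds at any acceleration $k$ when the dual Lyapunov exponents split either completely or as little as possible. In the second case the extension has index $k$.

## 1. Introduction

### 1.1. Overview

Let $v$ be real analytic on $\mathbb T=\mathbb R/\mathbb Z$, let $\alpha$ be irrational, and consider
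$$(H_\theta u)_n=u_{n+1}+u_{n-1}+v(\theta+n\alpha)u_n .$$
Write $\Sigma$ for the spectrum, $L$ for the Lyapunov exponent and $N$ for the integrated density of states. Put
$$\beta(\alpha)=\limsup_{n\to\infty}\frac{-\log\|n\alpha\|}{n}.$$

Ge and Jitomirskaya [GJ1] proved the sharp arithmetic transition at Type I energies, which for $L>0$ are those of acceleration one. There the spectrum is singular continuous where $0<L<\beta(\alpha)$, and localized for almost every $\theta$ where $L>\beta(\alpha)$.

This formula cannot be the whole answer at acceleration two. The potential $2\lambda\cos4\pi\theta$ gives an almost Mathieu operator with threshold $\beta(2\alpha)$, which can equal $2\beta(\alpha)$. We determine the threshold at acceleration two with no assumption on $v$.

### 1.2. Main results

In a spectral gap, $N$ takes a value $j+n\alpha$ with $j,n\in\mathbb Z$, called the label of the gap. Near a supercritical energy of acceleration two there are two possibilities, which we call *split* and *rigid*.

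In the split case the threshold is $\beta(\alpha)$. In the rigid case exactly one of $n$, $j$, $j+n$ has constant parity over the nearby gaps, and this determines the threshold.

| constant parity | group $\Gamma_E$ | threshold |
|---|---|---|
| $n$ | $\frac12\mathbb Z+\alpha\mathbb Z$ | $\beta(2\alpha)$ |
| $j$ | $\mathbb Z+\frac\alpha2\mathbb Z$ | $2\beta(\frac\alpha2)$ |
| $j+n$ | $\mathbb Z+\frac{1+\alpha}2\mathbb Z$ | $2\beta(\frac{1+\alpha}2)$ |

Precise statements follow in Sections 1.5 and 1.6.

### 1.3. Historical background and main difficulties

For the almost Mathieu operator the transition was established in [AYZ1, JL]. Han [H] treated even potentials at acceleration one, and [GJ1] needs no evenness. For general analytic potentials, Bourgain and Goldstein [BG] proved localization for almost every frequency. Ge and Jitomirskaya [GJ2] recently proved it for every Diophantine frequency and every acceleration. Acceleration two is not exceptional: for Diophantine frequencies it occupies positive measure for an open set of potentials [LWWZ]; see also [LWX].

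At acceleration $k$ an energy carries $2k$ phases. As the energy grows, $k$ of them increase and $k$ decrease. For $k=1$ the two phases therefore have different velocities, and their resonances disappear after a small set of energies is removed. For $k\ge2$, two phases may keep a constant difference, and removing energies does not help. The arithmetic of this constant then decides the spectral type. To locate the transition we have to identify the constant exactly.

### 1.4. Setup and definitions

Let $L(z,y)$ be the Lyapunov exponent of $(\alpha,A_z(\cdot+iy))$, where
$$A_z(\theta)=\begin{pmatrix}z-v(\theta)&-1\\1&0\end{pmatrix},\qquad z\in\mathbb C .$$
It is convex and piecewise affine in $y$, with slopes in $2\pi\mathbb Z$ [A1]. A *turning point* of multiplicity $m$ is a point where the slope jumps by $2\pi m$.

Let $E\in\Sigma$ be supercritical, that is, $L(E)>0$. Then $y=0$ is a turning point of multiplicity $2k$, where $k=\omega(E)\ge1$ is the acceleration. For complex $z$ near $E$ it becomes $2k$ turning points
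$$y_1(z)\le\dots\le y_{2k}(z).$$
Up to a constant factor, these are dual Lyapunov exponents [GJYZ].

**Definition.** The energy $E$ is *split* if the $y_i(z)$ are distinct for some $z$ in every neighborhood of $E$. It is *rigid* if $y_1=\dots=y_k$ and $y_{k+1}=\dots=y_{2k}$ throughout a complex neighborhood of $E$.

Energies of acceleration one are both split and rigid.

Put $\Gamma_0=\mathbb Z+\alpha\mathbb Z$. For split $E$ let $\Gamma_E=\Gamma_0$. For rigid $E$ let $\Gamma_E$ be the group generated by $\Gamma_0$ and the numbers
$$\frac{N(E')-N(E'')}{k},\qquad E',E''\in I\setminus\Sigma ,$$
where $I$ is a small interval around $E$. This group lies between $\Gamma_0$ and $\frac1k\Gamma_0$, so it stabilizes as $I$ shrinks.

The *height* of $\gamma=j+n\alpha$, with $j,n\in\mathbb Q$, is $h(\gamma)=|n|$. Set
$$\beta(\Gamma)=\limsup_{\gamma\in\Gamma,\ h(\gamma)\to\infty}\frac{-\log|\gamma|}{h(\gamma)} .$$
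Then $\beta(\alpha)\le\beta(\Gamma_E)\le k\beta(\alpha)$. *Anderson localization* means pure point spectrum with exponentially decaying eigenfunctions.

### 1.5. Spectral results

Throughout, $v$ is an arbitrary real analytic potential and $\beta(\alpha)>0$.

**Theorem 1.1.** Let $S=\{E\in\Sigma: L(E)>0,\ \omega(E)\le2\}$. The group $\Gamma_E$ is defined and locally constant on $S$. For almost every $\theta$:

1. $H_\theta$ has Anderson localization on $S\cap\{L(E)>\beta(\Gamma_E)\}$;
2. $H_\theta$ has purely singular continuous spectrum on $S\cap\{L(E)<\beta(\Gamma_E)\}$.

**Theorem 1.2.** The same holds with $S$ replaced by the set of all split or rigid energies, of any acceleration.

At split energies, part (2) is known and holds for every $\theta$ [AYZ1].

### 1.6. Structural results

**Theorem 1.3.** The split energies and the rigid energies each form a relatively open subset of $\Sigma$. Every supercritical energy of acceleration two is split or rigid.

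**Theorem 1.4.** If $E$ is rigid, then $[\Gamma_E:\Gamma_0]=\omega(E)$. In particular, $\Gamma_E$ is locally constant.

Theorem 1.1 follows from Theorems 1.2–1.4. For example, an energy of acceleration two has threshold $\beta(\alpha)$ if it is a limit of spectral energies of acceleration one. The same is true if labels from three of the four parity classes of $(j,n)$ accumulate at it.

We do not settle the general problem. Energies of acceleration at least three that are neither split nor rigid are not covered. We also say nothing on the line $L=\beta(\Gamma_E)$, and in the range $\beta(\alpha)\le L<\beta(\Gamma_E)$ we exclude eigenvalues only for almost every phase.

## 2. Main ideas

We work with the dual center of [GJ1], realized on weighted spaces as in [LWYZ].

1. *An algebraic model.* Along exponentially good convergents $p/q$, the turning points are exponentially well approximated using the roots of a polynomial of degree $2k$. An energy estimate then shows that local coincidences propagate. This gives Theorem 1.3.

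2. *Positions do not drift.* A root determines a phase only modulo $1/q$. The missing information is a residue modulo $q$, the position of an approximate eigenfunction. At rigid energies we show that positions barely depend on the energy. The periodic frames we use follow Avila [A2]; see [IM] for invariant metrics in higher-dimensional almost reducibility.

3. *Gaps identify the constants.* We move the energy until a chosen increasing phase meets a chosen decreasing one. A Wronskian argument in the tradition of [P, AYZ2] opens a gap there, and its label determines the unknown constant. The idea of probing phases of equal velocity by such a collision appears in [GJ2], where it is used to separate them.

4. *The two sides of the transition.* Above the threshold we run a KAM scheme modeled on [HY], in which the gaps keep the constants exact at every step. Completeness follows by a count as in [GJ1]. Below the threshold, the periodic bands are too wide to allow an eigenfunction.

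### 2.1. Structure of the rest of the paper

Sections 3 and 4 set up the tools. Sections 5 and 6 prove Theorems 1.3 and 1.4. Sections 7 and 8 prove the two parts of Theorem 1.2.

## 3. Preliminaries

Write $e(x)=e^{2\pi ix}$ and $\mathbb T_r=\{x\in\mathbb C/\mathbb Z:|\Im x|\le r\}$. Congruences between phases are modulo $1$. We use the following results.

- **(P1)** Lyapunov exponents of analytic cocycles are jointly continuous in the frequency and the cocycle at irrational frequencies. If $L(z,y)>0$ and $y$ is not a turning point, then $A_z(\cdot+iy)$ is uniformly hyperbolic [A1, AJS].
- **(P2)** $L(z)=\int\log|z-E|\,dN(E)$, and $N(E)\in\Gamma_0$ for real $E\notin\Sigma$ [DF].
- **(P3)** For every $\theta$, there is no absolutely continuous spectrum in $\{L>0\}$ [LS] and no eigenvalue in $\{L<\beta(\alpha)\}$ [AYZ1].
- **(P4)** The set $\Sigma\cap\{L>0\}$ contains no interval [GJY].

Fix a supercritical energy $E_0$, put $k=\omega(E_0)$, and fix $0<r<r_1<r_2<L(E_0)/2\pi$. Let $p/q$ run over the convergents of $\alpha$ with
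$$\|q\alpha\|\le e^{-bq},\qquad b=\min\{1,\beta(\alpha)/2k\}.$$
Positive constants $c,\kappa,C$ depend only on $v$ and these data, and may change from line to line.

Next choose $\epsilon$ small in terms of these constants. Then choose a small open square $U$ centered at $E_0$. On a neighborhood of the closure of its dilate $4U$, we require that $L(z,y)>2\pi r_2$ for $|y|\le\epsilon$, that $|L(z)-L(E_0)|<\epsilon$, and that $|y_i(z)|<\epsilon/4$, with no other turning points in $[-\epsilon,\epsilon]$. Finally take $q$ large. Constants in $O(\cdot)$ may depend on $\epsilon$ and $U$.

For $z\notin\Sigma$ the slope of $L(z,\cdot)$ at $0$ vanishes. Hence
$$y_k\le0\le y_{k+1},\qquad y_i(\bar z)=-y_{2k+1-i}(z),\tag{3.1}$$
and both inequalities are strict exactly when $z\notin\Sigma$. Since $L(z,\epsilon)$ is harmonic in $z$,
$$L=2\pi\sum_{i>k}y_i+\text{harmonic},\qquad dN=\Delta\sum_i\max(y_i,0).\tag{3.2}$$

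Once a parameter $s\ge\epsilon$ is specified, $\lesssim$ denotes inequality up to a factor $e^{Csq}$. A frame is *$s$-bounded* if it and its dual frame have norm $\lesssim1$.

## 4. The dual center and its rational approximants

### 4.1. The center

For real $a$ near $\alpha$ put
$$(\widehat H^a_xf)_n=\sum_m\hat v_mf_{n+m}+2\cos2\pi(x+na)f_n .$$
Let $X_y=\{f:(e^{-2\pi yn}f_n)\in\ell^2\}$ and $X=X_\epsilon+X_{-\epsilon}$. Define
$$\mathcal C^a(z,x)=\{f\in X:\widehat H^a_xf=zf\}.$$

On $X_y$, the Fourier transform turns $\widehat H^a_x-z$ into the operator
$$F(\theta)\mapsto e(-x)F(\theta+a)+e(x)F(\theta-a)+(v(\theta)-z)F(\theta)$$
on the circle $\Im\theta=-y$. Let $\epsilon/2\le|y|\le\epsilon$ and $x\in\mathbb T_{r_2}$. By uniform hyperbolicity this operator has the inverse $\sum_nG_\theta(0,n)e(-nx)F(\theta+na)$, where $G_\theta$ is the Green's function. Call the inverse $R_\pm$ according to the sign of $y$. By analyticity, it is consistent for different $y$ of the same sign.

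Let $\chi=1_{[0,\infty)}$. The commutator $B=[\widehat H^a_x,\chi]$ does not depend on $a$ or $x$, and it maps $X$ compactly into $X_\epsilon\cap X_{-\epsilon}$. For $f\in\mathcal C^a$ we have $\chi f=R_+Bf$ and $(\chi-1)f=R_-Bf$. Therefore $(R_+-R_-)B$ is a compact projection onto $\mathcal C^a$.

This projection is holomorphic in $(z,x)$. It is Lipschitz in $a$, by the resolvent identity with an intermediate weight. By the Oka–Grauert principle $\mathcal C^\alpha$ is a trivial bundle, and the projection transfers a frame to $\mathcal C^a$.

The shift $(Mf)_n=f_{n+1}$ maps $\mathcal C^a(z,x)$ to $\mathcal C^a(z,x+a)$. We obtain analytic cocycles $M^a(z,x)$, Lipschitz in $a$, whose iterates satisfy
$$\|M^a_n\|=O(e^{2\pi\epsilon|n|}).$$

Suppose a section $f$ of $\mathcal C^\alpha$ satisfies $\|Mf(x)-e(\theta)f(x+\alpha)\|\le\delta$ on $\mathbb T$, with $\theta$ real. Then $f(x)_n=e(n\theta)f(x+n\alpha)_0+O(\delta|n|e^{2\pi\epsilon|n|})$. Write $f(x)_0=\sum u_ne(nx)$. The dual equation gives
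$$\|(H_\theta-z)u\|=O(\delta),\qquad\|f\|_{L^2}=O(\|u\|+\delta).\tag{4.1}$$
For the second bound, note that finitely many coordinates control the norm on $\mathcal C^\alpha$.

### 4.2. The roots

Let $\mathcal T(z,\theta)$ be the trace of the $q$-step Schrödinger transfer matrix at frequency $p/q$. The operator $\widehat H^{p/q}_x-z$ is $q$-periodic. Its symbol at the multiplier $w=e(q\theta)$ has determinant $\pm(\mathcal T(z,\theta)-2\cos2\pi qx)$. By Floquet theory, the eigenvalues of $M_q^{p/q}$ are the zeros of this determinant in $|\Im\theta|<\epsilon$, with multiplicity.

On a uniformly hyperbolic circle, $q^{-1}\log|\mathcal T|\to L(z,\Im\theta)$, locally uniformly. By the argument principle, $\dim\mathcal C^a=2k$, and the imaginary parts of the zeros converge to the $y_i$.

We call the zeros $w_i(z)=e(q\theta_i(z))$ of $\mathcal T$ the *roots*, and order them by $\Im\theta_i$. At a root, $z$ is an eigenvalue of a matrix within $C|\Im\theta_i|$ of a Hermitian matrix. Hence
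$$|\Im\theta_i(z)|,\ |y_i(z)|\ge|\Im z|/C.\tag{4.2}$$

The characteristic polynomial of $M_q^{p/q}$ has coefficients bounded by $e^{C\epsilon q}$. Thus, as multisets,
$$|w_i(z)-w_i(z')|\le e^{C\epsilon q}|z-z'|^{1/2k}.\tag{4.3}$$
These coefficients are also $1/q$-periodic on $\mathbb T_{r_2}$. So for $x\in\mathbb T_{r_1}$ the eigenvalues of $M_q^{p/q}$ are within $e^{-cq}$ of the roots. The same is true of $M^a_q$ for $a$ between $p/q$ and $\alpha$.

**Lemma 4.1.** The Lyapunov exponents of $M^\alpha(z,\cdot)$ are $-2\pi y_i(z)$, and
$$|\Im\theta_i(z)-y_i(z)|\le e^{-cq}.$$
If all $|\Im\theta_i(z)|\ge e^{-cq}$, then $M^a(z,\cdot)$ is uniformly hyperbolic for all $a$ between $p/q$ and $\alpha$.

*Proof.* The first assertion follows from (P1). Fix a small $c'$, and suppose $|y|\le\epsilon$ is at distance at least $e^{-c'q}$ from every $\Im\theta_i$. Then $W(x)=e^{2\pi qy}M_q^a(z,x)$ has resolvent bounded by $e^{C(\epsilon+c')q}$ on the unit circle. Let $P_\pm$ be its spectral projections outside and inside the circle, and put
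$$\mathcal Q=\sum_{n\ge1}(W^{-n}P_+)^*W^{-n}P_+-\sum_{n\ge0}(W^nP_-)^*W^nP_- .$$
Then $W^*\mathcal QW-\mathcal Q=P_+^*P_++P_-^*P_-\ge\frac12$. Parseval's identity for the resolvent bounds $\mathcal Q$ and $\partial_x\mathcal Q$ by $e^{C(\epsilon+c')q}$. Since $\|qa\|\le e^{-bq}$,
$$W(x)^*\mathcal Q(x+qa)W(x)-\mathcal Q(x)\ge\tfrac14 .$$
By the cone criterion, $(qa,W)$ is uniformly hyperbolic, with unstable dimension $\operatorname{rank}P_+$. For $a=\alpha$ this gives $\#\{y_i<y\}=\#\{\Im\theta_i<y\}$ for every such $y$, and the estimate follows. The case $y=0$ gives the last assertion. ∎

We will also use a simpler consequence of the cone criterion. If a constant diagonal cocycle is perturbed by $O(\delta)$, its Lyapunov exponents change by $O(\delta)$.

### 4.3. The current

As in [GJ2], consider the Hermitian form $J(f,g)=i\langle Bf,g\rangle$. For real $x$ and $f,g\in\mathcal C^a(z,x)$, the dual equation gives
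$$J(f,g)-J(Mf,Mg)=2\,\Im z\,f_0\overline{g_0}.\tag{4.4}$$
Let $\mathcal E^\pm$ be the spaces of solutions decaying at $\pm\infty$. For $\Im z>0$, the form $\pm J$ is nonnegative on $\mathcal E^\pm$. For real $z$ in a gap, $J$ vanishes on each of them.

For real $z$ and $x$, the form $J$ is nondegenerate. Indeed, if $Bf$ annihilates $\mathcal C^a$, then $R_+^*=R_-$ gives $f=(R_+-R_-)Bf=0$. Limits of the $k$-dimensional spaces $\mathcal E^\pm$ show that the signature at $E_0$ is $(k,k)$.

Split $\mathcal C^\alpha(E_0,x)$ into $J$-orthogonal positive and negative subbundles. Approximate their coordinate maps by trigonometric polynomials $\pi^\pm(x):X\to\mathbb C^k$. After shrinking $U$, for $a$ near $\alpha$ and real $x$ we have
$$\|f\|=O(|\pi^\pm(x)f|)\quad\text{whenever }f\in\mathcal C^a(z,x),\ \pm J(f,f)\ge0.\tag{4.5}$$

**Lemma 4.2.** Let $\eta=\Im z>0$ and $\theta\in\mathbb R$. Let $f_1,f_2$ be holomorphic sections of $\mathcal C^\alpha$ of norm $\lesssim1$ on $\mathbb T_r$, whose unit linear combinations have norm $\gtrsim1$ on $\mathbb T$. Suppose that on $\mathbb T$
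$$Mf_1=\lambda_1f_1(\cdot+\alpha)+O(\delta^3),\qquad Mf_2=(\lambda_2f_2+\zeta f_1)(\cdot+\alpha)+O(\delta^3),$$
where $|\lambda_i-e(\theta)|\le\delta$ and $|\zeta|\lesssim1$. Then $\eta\lesssim\delta^{3/2}$.

*Proof.* We may assume $\delta\le e^{-C'sq}$ with $C'$ large. Put $J_{ij}=\int J(f_i,f_j)\,dx$. By (4.1), $\|(f_1)_0\|_{L^2}\gtrsim1$. Integrating (4.4) for the pairs $(f_1,f_1)$ and $(f_2,f_1)$ gives
$$\eta\lesssim\delta|J_{11}|+\delta^3\lesssim\delta,\qquad|\zeta J_{11}|\lesssim\delta .$$
This proves the lemma if $|\zeta|\ge\delta^{1/2}$.

Otherwise, (4.1) gives two sequences with residuals $\lesssim\delta^{1/2}$ and with $|u_n|\lesssim e^{-2\pi r|n|}$. Summing from infinity shows that their Wronskian is $\lesssim\delta^{1/2}$. So some unit combination has $|u_0|+|u_1|\lesssim\delta^{1/4}$, and therefore
$$|u_n|\lesssim\min\{C^{|n|}\delta^{1/4},e^{-2\pi r|n|}\}.$$
Thus $\|u\|\lesssim\delta^\kappa$, which contradicts the second bound in (4.1). ∎

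### 4.4. Frames and positions

At frequency $p/q$, define $(\mathcal Lf)(x+p/q)=M(x)f(x)$, so that $\mathcal L^q=M_q$. Take a group of roots at $z_0$ that is $e^{-sq}$-separated from the remaining roots, where $\epsilon\le s\ll c$. The group may contain all the roots.

On the corresponding spectral subbundle let $R=M_q^{1/q}$, for a branch whose cut stays a fixed distance from the group. Then $\mathcal A=\mathcal LR^{-1}$ satisfies $\mathcal A^q=1$ and $\|\mathcal A^n\|\lesssim1$.

**Lemma 4.3.** For $|z-z_0|\le e^{-Csq}$ and $|\Im x|<r_1$, this subbundle has an $s$-bounded holomorphic frame with
$$\mathcal Af_i=e(l_ip/q)f_i,\qquad l_i\in\mathbb Z/q\mathbb Z .$$

*Proof.* At $z_0$, average the metric over the powers of $\mathcal A$, and lift the bundle to the strip. By Wiener–Masani factorization [WM], there is a holomorphic frame, bounded together with its dual, that is orthonormal on both boundary lines. It is unique up to a constant unitary matrix.

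Consequently $\mathcal A$ and the translation $x\mapsto x+1$ act on it by commuting unitaries. Diagonalize them, and multiply each vector by a factor $e(\tau x)$, $|\tau|\le1$, to make it periodic. The bounds hold on the boundary, and hence inside by the maximum principle.

For nearby $z$, apply the spectral projection and then the projection $\frac1q\sum_ne(-nl_ip/q)\mathcal A(z)^n$. ∎

We call $l_i$ the *position* of $f_i$, and write $|l|$ for the distance from $l$ to $q\mathbb Z$. Multiplying $f_i$ by $e(nx)$ changes its position by $-n$.

Since $R$ commutes with $\mathcal A$, its entry $R_{ij}$ contains only Fourier modes congruent to $l_i-l_j$. Thus
$$|R_{ij}(x)|\lesssim e^{-2\pi(r_1-|\Im x|)|l_i-l_j|},\qquad x\in\mathbb T_r.\tag{4.6}$$
The same reasoning applies to the transition matrix between two such frames. Expanding its determinant shows that *the positions of two $s$-bounded frames agree up to $Csq$, after a permutation*.

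## 5. Split and rigid energies. Proof of Theorem 1.3

**Lemma 5.1.** Suppose $m$ turning points coincide on a disc and differ from the others. Their common value is $\Im\psi$ for a holomorphic function $\psi$. On smaller discs, the corresponding roots are
$$e(q\psi(z))\big(\omega_i+O(e^{-cq})\big),$$
where the $\omega_i$ are unimodular and independent of $z$.

*Proof.* The common value is a limit of the harmonic functions $\frac1m\sum\Im\theta_i$. By Lemma 4.1, the numbers $w_ie(-q\psi)$ have modulus $1+O(qe^{-cq})$. Their elementary symmetric functions $\sigma_j$ are holomorphic, and
$$|\sigma_m|=1+O(qe^{-cq}),\qquad\sigma_j/\sigma_m=\overline{\sigma_{m-j}}+O(qe^{-cq}).$$
Gradient estimates for harmonic functions give $\sigma_j'=O(qe^{-cq}/\operatorname{dist}(z,\text{boundary}))$. Now integrate and take roots. ∎

**Lemma 5.2.** Suppose a block of consecutive turning points is separated from the others near a closed disc $D$. If two members of the block differ by a constant $\tau$ on an open subset of $D$, then at every point of $D$ some two members differ by $\tau$.

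*Proof.* Shrink the open set so that the multiplicities are constant on it. By Lemma 5.1, on a smaller disc some ratio $w_j/w_i$ equals $\omega(1+O(e^{-cq}))$, where $|\omega|=e^{-2\pi q\tau}$.

Let $0<\sigma<c/4$. Take a smooth $\varphi\ge0$ equal to $1$ on $(-\infty,-2\sigma]$ and to $0$ on $[-\sigma,\infty)$. Summing over the block, put
$$g_{ij}=\frac1q\log\Big|1-\frac{w_j}{\omega w_i}\Big|,\qquad\Phi=\sum_{i\ne j}\varphi(g_{ij}).$$
Then $\Phi\ge1$ on a fixed disc. If the conclusion fails, then $\Phi=0$ on another fixed disc for large $q$. By the Poincaré inequality, it suffices to prove $\int_D|\nabla\Phi|\to0$.

The function $\sum e^{g_{ij}}$ is subharmonic and uniformly bounded. Bounding its Riesz mass gives $\sum\int_D|\nabla\varphi(g_{ij})|^2=O(1)$.

Next take a convex $\Psi$ with $\Psi(0)=0$, $|\Psi'|\le3$, and $\Psi''\ge e^{cq}$ on $[-2e^{-cq},2e^{-cq}]$. The function $\sum\Psi(\Im(\theta_j-\theta_i)-\tau)$ is also subharmonic and uniformly bounded. By Lemma 4.1,
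$$\int_{D\cap\{y_j-y_i=\tau\}}|\theta_j'-\theta_i'|^2=O(e^{-cq}).$$
Since $|\nabla\varphi(g_{ij})|=O(e^{2\sigma q}|\theta_j'-\theta_i'|)$, this set contributes $o(1)$.

The rest of the support of $\nabla\varphi(g_{ij})$ lies in $\{0<|y_j-y_i-\tau|\le e^{-\sigma q}\}$, whose area tends to zero. It contributes $o(1)$ by the Cauchy–Schwarz inequality. ∎

**Proof of Theorem 1.3.** Openness of rigidity follows from (3.1). If $E_0$ is split, Lemma 5.2 with $\tau=0$ shows that the turning points are distinct on a dense subset of $U$. So nearby spectral energies are split.

Let $k=2$. By (P4), $U\setminus\Sigma$ is connected, and there the block $\{y_3,y_4\}$ is separated from $\{y_1,y_2\}$. By Lemma 5.2, the interior of $\{y_3=y_4\}$ is relatively closed in $U\setminus\Sigma$. If it is nonempty, $E_0$ is rigid by (3.1). Otherwise $\{y_3\ne y_4\}$ and $\{y_1\ne y_2\}$ are open and dense, and $E_0$ is split. ∎

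We now state the normal form needed later. Fix a set of representatives of $\Gamma_{E_0}/\Gamma_0$. From here on, $\theta_i$ denotes a holomorphic phase, no longer ordered by imaginary part.

**Proposition 5.3.** Let $E_0$ be split or rigid, and let $K_0$ be large. For small $\epsilon$, along a subsequence of $q$, there are $s\in[\epsilon,C_{K_0}\epsilon]$ and sets $G_q\subset\Sigma\cap U$ with $dN(U\setminus G_q)\to0$ and the following property. Put $t=K_0s$. On a disc of radius $e^{-Csq}$ around each point of $G_q$, there is an $s$-bounded holomorphic frame on $\mathbb T_r$ in which
$$M^\alpha(z,x)=\operatorname{diag}\big(e(\theta_i(z))\big)+O(e^{-tq}).\tag{5.1}$$
The indices are divided into *families*: singletons in the split case, and two sets of size $k$ in the rigid case. Moreover:

- (a) within a family, $\theta_i-\theta_j=\gamma_i-\gamma_j$, where the $\gamma_i$ are distinct representatives;
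- (b) for indices in different families, $|\theta_i'-\theta_j'|\gtrsim1$;
- (c) either $\theta_i$ is real on the real axis and $|\theta_i'|\ge1/C$, or $|\Im\theta_i|\gtrsim1$.

The derivatives in (b) and (c) are constant on the disc up to factors $1+o(1)$. The constants $C$ do not depend on $K_0$.

*Proof in the split case.* By Lemma 5.2, two turning points cannot differ by a nonzero constant on an open set, because they all coincide at $E_0$. Hence, on a dense set, the turning points are distinct and have distinct gradients. Put
$$\mathrm{Disc}=\prod_{i\ne j}(w_i-w_j),\qquad D_q=\mathrm{Disc}\prod_{i\ne j}\big(\mathrm{Disc}\cdot(\theta_i'-\theta_j')\big).$$
The function $D_q$ is holomorphic, and each of its displayed factors is at most $e^{C\epsilon q}$. At points of the dense set, $u_q=q^{-1}\log|D_q|\ge-C\epsilon$ for large $q$. So a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $u$, and $u\ge-C\epsilon$ everywhere by upper semicontinuity.

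The functions $\max(u_q,-C\epsilon)$ have the same limit. Since $dN$ has a continuous logarithmic potential, the difference of the two sequences tends to zero in $L^1(U,dN)$. Take $G_q=\Sigma\cap U\cap\{u_q\ge-2C\epsilon\}$, and let $s$ be a large multiple of $\epsilon$.

At points of $G_q$, both the roots and the velocities $\theta_i'$ are $e^{-sq}$-separated. Lemma 4.3, applied to each root, gives (5.1) and (b). For real $z$ the roots are symmetric under $w\mapsto1/\bar w$. Together with their separation and (4.2), this gives (c). Cauchy estimates on a smaller disc give the statement about derivatives. ∎

## 6. Gap labels at rigid energies. Proof of Theorem 1.4

Let $E_0$ be rigid, and put $U^+=U\cap\{\Im z\ge0\}$. Let $\Gamma$ be the group of Section 1.4 for $I=U\cap\mathbb R$. Fix finitely many gap points in $I$ that suffice to generate it.

By (3.2), the two turning points on $U^+$ are $\Im\psi_\pm$, where
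$$\psi_\pm(z)=\pm\frac{i}{2\pi k}\int\log(z-E)\,dN(E)+\text{a holomorphic function on }4U .$$
Put $\phi=\psi_+-\psi_-$. By the symmetry in (3.1), for real $E$,
$$\Re\phi(E)=N(E)/k+\text{const},\qquad\Im\phi(E)=0\iff E\in\Sigma.\tag{6.1}$$

We have
$$|\psi_\pm(z)-\psi_\pm(z')|\le e^{C\epsilon q}|z-z'|^\kappa+e^{-cq}.\tag{6.2}$$
For the imaginary parts this follows from (4.3) and Lemma 4.1. It then holds for $N$ by (3.2), and for the real parts by the Poisson formula.

The proof of Lemma 5.1 applies down to height $e^{-cq}$. Below that height we use (4.3) and (6.2). Thus throughout $U^+$ the roots are
$$e(q\psi_\pm(z))\,\omega_i^\pm+O(e^{-cq}),\qquad1\le i\le k.\tag{6.3}$$
The two signs give the two families.

### 6.1. Positions do not drift

Fix constants $K_0\ll K_1\ll K$, and take $\epsilon$ small in terms of $K$. By the pigeonhole principle, there is $s\in[\epsilon,K^{2k^2}\epsilon]$ such that no $|\omega_i^\pm-\omega_j^\pm|$ lies in $(e^{-Ksq},e^{-sq}]$.

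Within each family, replace constants that are $e^{-Ksq}$-close by a common value. The corresponding roots form a *cluster*, and (6.3) now holds with error $e^{-Ksq/2}$. Write $\omega_i^\pm=e(q\vartheta_i^\pm)$, with the same real $\vartheta$ throughout a cluster. On each cluster use the branch of $R$ near $e(\psi_\pm+\vartheta_i^\pm)$.

A ratio of two numbers in (6.3) from different families can equal a ratio within one family only when $e(q\phi)$ lies in a certain set $\mathcal F$. This set consists of at most $C$ points of the unit circle. Call $z\in U^+$ *good* if
$$\operatorname{dist}(e(q\phi),\mathcal F)\ge e^{-C_1\epsilon q}$$
at $z$ and on the vertical segment above it.

The good set is connected. Given $C_0$, for large $C_1$ it contains all points with $\Im z\ge e^{-C_0\epsilon q}$, by (4.2). By (6.2), it also contains
$$G_q=\{E\in\Sigma\cap U:\operatorname{dist}(e(q\phi(E)),\mathcal F)\ge e^{-\epsilon q}\}.$$
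By (6.1), $dN(U\setminus G_q)=O(e^{-\epsilon q})$.

**Proposition 6.1.** There are residues $l_i^\pm$, independent of $z$, such that at every good point the clusters have $s$-bounded frames with these positions.

*Proof.* Lemma 4.3 gives frames at each good point. Along a path in the good set we obtain a finite chain of frames, in which each position moves by at most $C_2sq$ at each step. We bound the total drift of the differences, and then of the sum, of the positions in a family.

*Differences.* Let $\mathcal S=\operatorname{Ad}\mathcal L$ act on endomorphism-valued sections, and put $T=\mathcal S^q=\operatorname{Ad}M_q$. Define
$$\chi_0(\zeta)=\prod_{\pm}\prod_{i,j}\big(\zeta-\omega_i^\pm/\omega_j^\pm\big).$$
Let $\chi_1(z,\zeta)$ be the polynomial quotient of $\prod_{i,j}(\zeta-w_i/w_j)$ by $\chi_0$. Choose a branch of $\zeta^{1/q}$ whose cut stays away from the zeros of $\chi_0$. Let $\varphi_n$ be the Hermite interpolant of $\zeta^{-n/q}$ at those zeros. For a residue $l$ put
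$$\Xi_l(z)=\chi_1(z,T)\,\frac1q\sum_{n=0}^{q-1}e(-nlp/q)\,\mathcal S^n\varphi_n(T).$$
We regard $\Xi_l$ as an operator from bounded holomorphic sections on $\mathbb T_r$ to continuous sections on $\mathbb T$. It is holomorphic on all of $4U$, including across the real axis. So $u_l=q^{-1}\log\|\Xi_l\|$ is subharmonic there, and $u_l\le C\epsilon$.

At a good point, $\chi_1(z,T)$ annihilates the maps between different families, up to $e^{-Ksq/C}$. On the maps within a family it has an inverse of norm at most $e^{C\epsilon q}$. On those maps, the sum is, up to the same error, the eigenprojection of $\mathcal ST^{-1/q}$ for the eigenvalue $e(lp/q)$.

The section $e(nx)f_i\otimes f_j^*$ is an eigenvector of $\mathcal ST^{-1/q}$ with eigenvalue $e((l_i-l_j+m_{ij}-n)p/q)$. Here $m_{ij}$ accounts for the branches and depends only on the two clusters. Let $d_l(z)$ be the distance from $l$ to the residues $l_i-l_j+m_{ij}$, taken over pairs within a family. Expanding in these sections gives
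$$e^{-Csq-2\pi rd_l}-e^{-Ksq/C}\le\|\Xi_l(z)\|\le e^{Csq-2\pi rd_l}+e^{-Ksq/C}.\tag{6.4}$$

Let $\mathcal J$ be the set of $l$ for which $d_l(z)\le2C_2sq$ at some good point. For such $l$ we have $u_l(z)\ge-Cs$. By the sub-mean inequality, $u_l\ge-C's$ on half the area of the top quarter of $U$. On that set, $d_l\le C''sq$ by (6.4). At any one point, at most $Csq$ residues satisfy this inequality. Integrating over the top quarter gives $\#\mathcal J\le Csq$.

Along the chain, $l_i-l_j+m_{ij}$ passes only through residues in $\mathcal J$. Its total drift is therefore at most $Csq$.

*Sums.* Put $g(x)=\det\pi^+(x)(f_1^+,\dots,f_k^+)$. By (4.5), $|g|\gtrsim1$ on $\mathbb T$, while $|g|\lesssim1$ on $\mathbb T_r$. Convexity of $y\mapsto\int\log|g(x+iy)|\,dx$ gives
$$|\deg g|\le Csq.\tag{6.5}$$

The residue $\sum l_i^++\deg g$ does not depend on the frame. Indeed, a nonvanishing function satisfying $F(x+p/q)=e(np/q)F(x)$ has degree $n$ modulo $q$. This residue is also locally constant in $z$. Hence $\sum l_i^+$ drifts by at most $Csq$. The same holds for the other family.

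It follows that each position drifts by at most $Csq$. Multiplying by factors $e(nx)$ removes the drift. ∎

Put $c_i^\pm=\vartheta_i^\pm+l_i^\pm p/q$. The phases of these frames are $\psi_\pm(z)+c_i^\pm$, and our task is to identify the constants $c_i^\pm$.

### 6.2. Collisions open gaps

**Lemma 6.2.** Let $\epsilon\le\tau\ll c$. If $E\in I$ and $\Im\phi(E)\ge e^{-\tau q}$, then the label $N(E)$ has height at most $C\tau q$.

*Proof.* By (4.5), $\mathcal E^\pm$ has a unique frame $\sigma^\pm$ with $\pi^\pm\sigma^\pm=1$. In a gap, the function $g(x)=\det J(\sigma^+,\sigma^-)$ does not vanish.

At frequency $\alpha$ write $M\sigma^\pm=\sigma^\pm(\cdot+\alpha)m^\pm$, and put $\mu=\det m^+/\det m^-$. In a gap, invariance of $J$ gives $\arg\mu(x)=\arg g(x)-\arg g(x+\alpha)$. In particular $\mu$ has degree zero. The function $\frac1{2\pi i}\int\log\mu\,dx$ is holomorphic in $z$, and its imaginary part is $k\Im\phi$. It therefore equals $k\phi$ up to a real constant. By (6.1),
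$$N(E)\equiv\text{const}-\alpha\deg g .$$

By Lemma 4.1, $\deg g$ does not change as the frequency moves to $p/q$. There, Lemma 4.3 gives $\tau$-bounded frames $f^\pm$ of $\mathcal E^\pm$, and
$$g=\frac{\det J(f^+,f^-)}{\det\pi^+f^+\ \overline{\det\pi^-f^-}} .$$
As in (6.5), each of the three determinants has degree at most $C\tau q$ in absolute value. ∎

**Proposition 6.3.** There is $s_1\in[s,C_{K_1}s]$ such that
$$c_i^\pm-c_1^\pm\equiv\gamma_i^\pm+n_i^\pm\alpha+O(e^{-K_1s_1q/C}),\qquad|n_i^\pm|\le Cs_1q .$$
For each sign, the $\gamma_i^\pm$ are distinct representatives of $\Gamma/\Gamma_0$.

*Proof.* The function $N$ is continuous and nonconstant near $E_0$, and the multiples of $\alpha$ are dense. So for each $i,j$ there are $E_{ij}\in\Sigma\cap\frac12U$ and an integer $l=O(1)$ with
$$\phi(E_{ij})+c_i^+-c_j^-\equiv l\alpha.\tag{6.6}$$
Also choose $E_*\in\Sigma\cap\frac12U$ with $\operatorname{dist}(e(q\phi(E_*)),\mathcal F)\ge1/C$.

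*Step 1: constant blocks.* At each of these $k^2+1$ energies $E$, apply Lemma 4.3 to the whole center, with parameter $\epsilon$. For large $C_0$, its disc contains the good point $z_1=E+ie^{-C_0\epsilon q}$.

On a cluster, two branches of $R$ differ by a root of unity. So at $z_1$ the frame of Proposition 6.1 is also an eigenframe for the operator $\mathcal A$ of the whole center. With respect to this operator, the positions of the two frames agree up to $Csq$. At $E_{ij}$, by (6.6), the positions of $f_i^+$ and $f_j^-$ differ by $l$.

By the pigeonhole principle, applied to all these energies at once, choose $s_1\ge Cs$ so that no difference of positions lies in $(s_1q,K_1s_1q]$. This divides the vectors into groups. Multiply by factors $e(nx)$ to make the positions in each group equal. The resulting frames are $s_1$-bounded.

By (4.6), for real $x$ the cocycle is now constant and block diagonal, with one block for each group. The error is $e^{-t_1q}$, where $t_1=K_1s_1/C$, and this remains true at frequency $\alpha$.

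At $z_1$, the transition matrix between the two frames is block diagonal up to the same error. So each block has one eigenvalue for each cluster vector in its group. Up to a common root of unity, these eigenvalues approximate those of $R$. Decrease $t_1$ by a constant factor. Then this description persists at $E+i\eta$ for $e^{-t_1q}\le\eta\le\Im z_1$, because different clusters remain separated there.

*Step 2: a gap near $E=E_{ij}$.* One block has two eigenvalues within $C|\phi(E+i\eta)-\phi(E)|$ of a common point of the unit circle. Triangularize this block and apply Lemma 4.2 with parameter $s_1$. For a large constant $C_3$, we obtain
$$|\phi(E+i\eta)-\phi(E)|\ge\eta^{3/4}\qquad\text{for }e^{-t_1q/4}\le\eta\le e^{-C_3s_1q}.\tag{6.7}$$

Suppose $\Im\phi\le\eta$ on the real interval of radius $\eta^{1/5}$ around $E$. The Poisson formula gives $\Im\phi(E+iy)=O(\eta+y\eta^{-1/5})$. Harnack's inequality then gives $|\phi'(E+iy)|=O(\eta/y+\eta^{-1/5})$. Integrate from $y=\eta^C$ to $y=\eta$, and use (6.2) below that. We get $|\phi(E+i\eta)-\phi(E)|=O(\eta^{4/5})$, contradicting (6.7).

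Thus for each such $\eta$ there is a gap point $E'$ with $|E'-E|\le\eta^{1/5}$ and $\Im\phi(E')>\eta$. By Lemma 6.2 and (6.2),
$$h(N(E'))\le C\log(1/\eta),\qquad|N(E')-N(E)|\le\eta^\kappa .$$

Two labels of height less than $q/2$ that differ by $o(1/q)$ are equal. So the label does not depend on $\eta$. It has height at most $Cs_1q$, and it is within $e^{-K_1s_1q/C}$ of $N(E_{ij})$. Subtracting two instances of (6.6) and using (6.1) gives the asserted formula.

*Step 3: distinctness.* Suppose $\gamma_i^+=\gamma_j^+$ with $i\ne j$. These two indices then belong to one cluster, and their positions differ by at most $Cs_1q$. So they lie in the same block at $E_*$.

Near $E_*$ the two families are separated. The product of the roots of one family is therefore holomorphic on a disc of radius $e^{-C\epsilon q}$. Hence $\Im\psi_+(E_*+i\eta)\le e^{C\epsilon q}\eta+e^{-cq}$.

Take $\eta=e^{-K_1s_1q/C'}$ with $C'$ large. Lemma 4.2 gives $\eta\le e^{Cs_1q}\eta^{3/2}$, which is false for large $K_1$. The other sign is treated in the same way. ∎

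### 6.3. The normal form

Rename $s_1$ as $s$, and put $t=K_0s$. Absorb $c_1^\pm$ into $\psi_\pm$, and remove the integers $n_i^\pm$ by factors $e(nx)$.

Let $m\le k$ be the largest integer with $(q\alpha-p)/m\in\Gamma$. For two vectors in one cluster, $\gamma_i-\gamma_j-(l_i-l_j)\alpha$ is, modulo $1$, a nonzero and exponentially small element of $\Gamma$ of height at most $q$. Such an element is a multiple of $(q\alpha-p)/m$. Hence $|l_i-l_j|\ge q/m-O(1)$.

By (4.6), near every good point the cocycle therefore has the form
$$\operatorname{diag}\big(e(\tilde\theta_i(z))\big)+F(z,x),\qquad\|F(z,x)\|\lesssim\|q\alpha\|+e^{-2\pi(r_1-|\Im x|)q/m}\tag{6.8}$$
on $\mathbb T_r$, at both frequencies $\alpha$ and $p/q$. On $U^+$ we have $\tilde\theta_i=\psi_\pm+\gamma_i^\pm+O(e^{-5tq})$.

**Proof of Proposition 5.3 in the rigid case.** Near a point of $G_q$, the product of the roots of either family is holomorphic, and it is unimodular on the real axis. Write it as $e(kq\bar\theta_\pm)$.

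On the upper half-disc, $\bar\theta_\pm-\psi_\pm$ is a real constant up to $e^{-cq}$. Define $\theta_i$ as $\bar\theta_\pm+\gamma_i^\pm$ minus this constant. By the two-constants theorem, $\tilde\theta_i-\theta_i=O(e^{-tq})$ on a smaller full disc. This gives (5.1) and (a), while (b) and (c) follow from (4.2). No subsequence is needed in this case. ∎

### 6.4. The gaps keep the constants exact

Let $I_0$ be an interval of length $\ell=e^{-Csq}$ meeting $G_q$, and let $A\subset I_0$. We form a *network* from the following pieces.

- The first piece is the comb $(I_0+i\ell)\cup(A+i[-\ell,\ell])$.
- The other pieces are at most $e^{Csq}$ short segments. They form paths in $\{\Im\phi\gtrsim1\}$ from the top of the comb to the fixed gap points.

Each piece carries a normal form (5.1). On the segments we take $\theta_i=\psi_\pm+\gamma_i^\pm$. Fix $0<r_0\le r$; constants may now depend on $r_0$.

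**Lemma 6.4.** Let $d\le e^{-tq/2}$, $\ell'\ge d^{1/20}$ and $\exp(-d^{-1/20})\le\rho\le d$. Suppose that on the $\ell'$-neighborhood of each piece there is an $s$-bounded holomorphic frame on $\mathbb T_{r_0}$ in which, for real $x$,
$$M^\alpha=\operatorname{diag}\big(e(\tilde\theta_i(z))\big)+O(\rho),\qquad|\tilde\theta_i-\theta_i|\le e^{-tq/4},$$
with holomorphic $\tilde\theta_i$. Suppose also that within each family
$$\delta_{ij}:=\tilde\theta_i-\tilde\theta_j-\gamma_i+\gamma_j=O(d).$$
Then $|\delta_{ij}|\le d^{-1/3}\rho$ on the $\ell'/2$-neighborhoods. Moreover, each family contains all the classes of $\Gamma/\Gamma_0$.

*Proof.* On the segments, the Lyapunov exponents force $\Im(\tilde\theta_i-\theta_i)=O(\rho)$. Hence $\tilde\theta_i-\theta_i$ has derivative $O(\rho/\ell')$.

At a junction of two pieces, expand the determinant of the transition matrix. We find a permutation along which each entry has a Fourier coefficient $\gtrsim1$ of order at most $Csq$. The corresponding phases differ by that multiple of $\alpha$, up to an error $\lesssim\rho$. A nonzero element of $\frac1k\Gamma_0$ of height at most $Csq$ has size at least $c/q$. So the permutation and the shifts are trivial, and the phases agree up to $\lesssim\rho$.

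Therefore $\tilde\theta_i-\theta_i$ equals a real constant $\lambda_i^\pm$ along all the paths, up to an error $\lesssim\rho/\ell'$.

At a gap point $E$, apply the same argument to the Gram matrix of $J$, which is nondegenerate and invariant. It matches the two families bijectively, in such a way that
$$\Re\phi(E)+\gamma_i^+-\gamma_j^-+\lambda_i^+-\lambda_j^-\equiv n\alpha,\qquad|n|\le Csq,$$
up to an error $\lesssim\rho/\ell'$.

At a second gap point $E'$, let the same $j$ be matched with $i'$. Subtract the two relations and use (6.1). The part lying in $\frac1k\Gamma_0$ is exponentially small and has height at most $Csq$, so it vanishes. Thus
$$\gamma_{i'}^+-\gamma_i^+\in\frac{N(E)-N(E')}k+\Gamma_0,\qquad|\lambda_i^+-\lambda_{i'}^+|\lesssim\rho/\ell' .$$
The set of classes $\gamma_i^+$ is therefore invariant under the generators of $\Gamma$, so it is all of $\Gamma/\Gamma_0$. It also follows that all the $\lambda_i^+$ agree up to $\lesssim\rho/\ell'$. The same holds for the other family.

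It remains to treat the comb. By (4.2), for $|\Im z|\ge d^{1/4}/2$ the two Lyapunov exponents are separated by much more than $d$. Hence $\Im\delta_{ij}=O(\rho)$ there, and $\delta_{ij}'=O(d^{-1/4}\rho)$ for $|\Im z|\ge d^{1/4}$.

Apply the sub-mean inequality to $\log|\delta_{ij}'|$ on circles of radius $\ell'/4$. The omitted strip occupies a fraction $O(d^{1/10})$ of each circle, and $|\log\rho|\le d^{-1/20}$. So the same derivative bound holds across the strip. Integrate it along the comb. ∎

**Proof of Theorem 1.4.** Apply Lemma 6.4 to the initial frames, with $\rho=d=e^{-tq/2}$. The $k$ distinct classes $\gamma_i^+$ exhaust $\Gamma/\Gamma_0$.

For $E\in\Sigma$ near $E_0$ we have $\Gamma_E\subset\Gamma_{E_0}$. Both groups have index $k$ over $\Gamma_0$, so they are equal. ∎

## 7. Reducibility to localization: proof of Theorem 1.2(1)

Let $\Gamma=\Gamma_{E_0}$ and assume $L(E_0)>\beta(\Gamma)$. Choose $r$ and $r_0$ with $2\pi(r-3r_0)>\beta(\Gamma)$. Then
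$$|\gamma|^{-1}=O\big(e^{2\pi(r-3r_0)h(\gamma)}\big),\qquad0\ne\gamma\in\Gamma.\tag{7.1}$$
Use Proposition 5.3 with $K_0$ large. Let $I_0$ be an interval of length $\ell=e^{-Csq}$ meeting $G_q$.

### 7.1. Reducibility

**Proposition 7.1.** There is a compact set $A\subset I_0$ with $|A|=(1-o(1))|I_0|$ and the following property. For $z\in A+i[-\ell,\ell]$, the cocycle $M^\alpha(z,\cdot)$ is analytically conjugate on $\mathbb T_{r_0}$ to $\operatorname{diag}(e(\theta_i^\infty(z)))$.

The phases $\theta_i^\infty(z)$ are distinct modulo $\Gamma_0$. The functions $\theta_i^\infty-\theta_i$ have supremum and Lipschitz constant at most $e^{-tq/4}$. The conjugacy is continuous in $z$.

*Proof.* Use the norms $\|F\|_y=\sum\|\hat F(l)\|e^{2\pi y|l|}$. Put $d_0=e^{-tq/2}$ and $d_{n+1}=d_n^2$. We describe one step, writing
$$d=d_n,\qquad Q=d^{-1/100},\qquad\sigma=Q^{-1/2}.$$

In the rigid case we work simultaneously on all the pieces of the network. In the split case we use only the vertical segments, and the appeals to Lemma 6.4 are not needed.

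Assume that on the $4Q^{-3}$-neighborhood of each piece the cocycle is
$$D(1+F),\qquad D=\operatorname{diag}(e(\theta_i(z))),\qquad\|F\|_y\le d,$$
where $r-2r_0<y\le r-r_0$ and property (a) holds exactly.

*Removing energies.* Delete from $A$ every point whose vertical segment contains a solution of
$$\operatorname{dist}(\theta_i-\theta_j+l\alpha,\mathbb Z)<2Q^{-2},\qquad|l|\le2kQ,$$
with $i,j$ in different families. By (b) and the Lipschitz bounds from earlier steps, the deleted length is $\lesssim Q^{-1}$. Elsewhere on the network, the imaginary parts already separate the families.

*Nonresonant modes.* The divisor of the mode $(i,j,l)$ is $e(\theta_j-\theta_i+l\alpha)-1$. Let $\gamma_*$ be a nonzero element of $\Gamma$ of smallest absolute value among those of height at most $2Q$. Put $\xi=|\gamma_*|$.

If $\xi\ge d^{1/10}$, put $Q'=Q$, and call only the diagonal means resonant.

If $\xi<d^{1/10}$, put $Q'=Q^{-3}/\xi$. Call a mode within a family resonant if $\gamma_j-\gamma_i+l\alpha\equiv n\gamma_*$ for an integer $n$. The functions with only resonant modes form an algebra. For such a mode, $|l|=|n|h(\gamma_*)+O(1)$, and $n=0$ only for the diagonal means.

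In both cases the nonresonant divisors with $|l|\le Q'$ are at least $cd^{1/10}$. In the first case this is immediate. In the second case, for different families, reduce $l$ modulo $kh(\gamma_*)$; this changes $l\alpha$ by $O(Q^{-3})$. Within a family, use that two independent elements of $\Gamma$ have determinant at least $k^{-2}$ in the basis $1,\alpha$.

By the contraction principle, as in [HY], a conjugacy $1+O(d^{9/10})$ removes these modes and leaves a perturbation of norm at most $2d$. The modes beyond $Q'$ have norm at most $2de^{-2\pi\sigma Q'}$ on the strip of width $y-\sigma$. Set them aside, and let $F$ now denote the remaining resonant polynomial.

*Resonant modes.* If $\xi\ge d^{1/10}$, then $F$ is constant and diagonal. Suppose $\xi<d^{1/10}$. By (7.1), the nonconstant part of $F$ has norm $O(d\xi)$ on $\mathbb T_{r_0}$. This is where the hypothesis $L(E_0)>\beta(\Gamma)$ enters.

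Apply Lemma 6.4 with $\rho=d\xi$, and absorb into $D$ the average of the diagonal means over each family. Then $\|F\|_{r_0}\le d^{1/2}\xi$.

Write $Y^\sharp=D^{-1}Y(\cdot+\alpha)D$, and let $P$ be the truncation to $|l|\le Q'$. We solve
$$Y^\sharp-Y+\lambda=P\big(F+FY-Y^\sharp\lambda\big)\tag{7.2}$$
for a resonant polynomial $Y$ of mean zero and a constant diagonal matrix $\lambda$. The divisors are comparable to $|n|\xi$. So (7.2) is a contraction on $\mathbb T_{r_0}$, and
$$\|Y\|_{r_0}=O(d^{1/2}),\qquad|\lambda|=O(\min\{d,d^{1/2}\xi\}).$$

We also need a bound on the wide strip. For $|l|\ge l_1:=CQ(1+d/\xi)$, the divisors exceed a large multiple of $d$. By (7.2), these modes of $Y$ have $\|\cdot\|_y$-norm at most $\frac12(1+\|Y\|_y)$. Hence
$$\|Y\|_y\le e^{Cl_1},\qquad\text{while }l_1=o(\sigma Q').$$
Therefore $(1+F)(1+Y)=(1+Y^\sharp)(1+\lambda)+O(e^{-\sigma Q'})$ on the strip of width $y-\sigma$.

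To bound the inverse, solve in the same way the approximate equation $(1+Y_1^\sharp)(1+F)=(1+\lambda_1)(1+Y_1)$. The product $Z=(1+Y_1)(1+Y)$ satisfies
$$Z^\sharp(1+\lambda)=(1+\lambda_1)Z+O(e^{-\sigma Q'/2}).$$
The mean of this equation shows that $\lambda_1-\lambda$ is of the size of the error. The other modes up to $Q'$ have divisors at least $c\xi$, and the higher modes of $Z$ are small by analyticity. So $Z$ is within $e^{-\sigma Q'/3}$ of a constant near $1$. It follows that $\|(1+Y)^{-1}\|_{y-\sigma}\le e^{Cl_1}$. We conjugate by $1+Y$.

*Closing the step.* In both cases the cocycle is now constant diagonal up to $d^4$ on the strip of width $y-\sigma$. Lemma 6.4 with $\rho=d^4$ shows that (a) holds up to $d^3$. Move this deviation into the perturbation. The new perturbation has norm at most $d^2$.

In each step the phases change by $O(d)$, with Lipschitz constant $O(dQ^3)$. On $\mathbb T_{r_0}$ the conjugacy is $1+O(d^{1/2})$. So the frames remain $s$-bounded there, as Lemma 6.4 requires, and they converge. The total loss of width is $o(1)$, and the total deleted length is $o(\ell)$.

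Finally, phases in one family are distinct modulo $\Gamma_0$ by (a). For different families this follows from the deletions. ∎

### 7.2. Completeness

Call $i$ *real* if the first alternative in (c) holds. For such $i$ and $E\in A$, the function $\Im\theta_i^\infty$ changes sign on the vertical segment through $E$. It is one of the turning points, so by (4.2) it can vanish only at $E$. Hence $\theta_i^\infty(E)$ is real.

By (4.1) with $\delta=0$, the operator at this phase has a normalized, exponentially decaying eigenfunction $u^{i,E}$ with eigenvalue $E$. Its shift by $n$ is an eigenfunction at phase $\theta_i^\infty(E)+n\alpha$, and has weight $|u_n^{i,E}|^2$ at the origin. Different triples $(i,E,n)$ give different pairs of phase and energy.

Integrate these weights over $\theta$ and sum over $n$. The total is
$$\sum_{i\text{ real}}|\theta_i^\infty(A)|=(1+o(1))\sum_{i\text{ real}}\int_{I_0}|\theta_i'|\,dE.\tag{7.3}$$

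On the other hand, the turning points equal $\Im\theta_i+O(e^{-tq})$ on the disc. Testing (3.2) against smooth cutoffs shows that the right side of (7.3) is $(1+o(1))\,dN(I_0)$.

Partition $U\cap\mathbb R$ into intervals of length about $\ell$, and use those meeting $G_q$. The eigenfunctions we have constructed carry averaged weight $dN(U)-o(1)$. The averaged spectral measure of $\delta_0$ in $U$ is exactly $dN(U)$.

Let $q\to\infty$. For almost every $\theta$, the spectral measure of $\delta_0$ in $U$ is then carried by exponentially decaying eigenfunctions. By covariance the same holds for $\delta_1$, and the pair $\delta_0,\delta_1$ is cyclic. A countable cover by squares $U$ completes the proof. ∎

## 8. Absence of eigenvalues: proof of Theorem 1.2(2)

By (P3), it remains to consider $\beta(\alpha)<\infty$ and a rigid energy $E_0$ with $L_0=L(E_0)<\beta(\Gamma)$. Fix $b'$ with
$$\max\{L_0,\tfrac23\beta(\alpha)\}<b'<\beta(\Gamma).$$
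Infinitely many primitive $\gamma\in\Gamma$ satisfy $|\gamma|\le e^{-b'h(\gamma)}$. Since $k\gamma\in\Gamma_0$, all but finitely many have the form $\pm(q\alpha-p)/m$, where $p/q$ is a convergent and $m$ is as in Section 6.3. Along these $q$,
$$\xi:=\|q\alpha\|\le ke^{-b'q/m}.$$

We will show that an energy $E$ lying in $G_q$ for infinitely many of these $q$ is not an eigenvalue of any $H_\theta$. The other energies form a $dN$-null set, so they carry no spectral measure for almost every $\theta$. Together with (P3), this proves the theorem.

Choose $r$ and then $\epsilon$ so that $L_0-2\pi r+t\le\nu$, where $\nu$ is small in terms of $b'-L_0$. Below, $C_k$ denotes constants depending only on $k$.

### 8.1. The periodic bands

Apply Lemma 6.4 to (6.8), with $A=I_0$ and $d=e^{-tq/2}$. It shows that (a) holds for the phases $\tilde\theta_i$ up to
$$\rho=e^{-(L_0/m-C_k\nu)q}.$$

For a representative $\gamma$ of $\Gamma/\Gamma_0$, the number $e(q\gamma)$ is within $O(\xi)$ of a $k$-th root of unity. That root is $1$ exactly for the $m$ classes generated by $(q\alpha-p)/m$. So for real $x$ the eigenvalues of $M_q^{p/q}$ form groups of $m$. Each group is within $\lesssim\rho$ of one function $e(q\tilde\theta_i(z))$, and different groups are separated by $\gtrsim1$.

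Let $H'$ be the periodic operator with frequency $p/q$ and phase $\theta$. Since $|\tilde\theta_i'|\ge1/C$, there is $\ell_0\gtrsim1$ such that the spectrum of $H'$ within distance $\ell_0$ of $E$ lies in one interval $I'$ of length $\lesssim\rho$.

By the maximum principle in $|\Im\theta|\le\epsilon$,
$$|\mathcal T(z,\theta)|\lesssim e^{qL_0}\prod_i|e(q\theta)-w_i(z)|.$$
So Cauchy's estimate gives, on $I'$,
$$|\partial_z\mathcal T|\lesssim e^{qL_0}\rho^{m-1},\qquad\text{and hence}\qquad|\partial_z\mathcal T|\le\Lambda:=e^{(L_0/m+C_k\nu)q}.$$

The bands solve $\mathcal T=2\cos2\pi qx$. Therefore the spectral measure of $(H',\delta_0)$ gives mass at most $Cq(\Lambda\eta)^{1/2}$ to any subinterval of $I'$ of length $\eta$.

### 8.2. Comparison with the quasiperiodic operator

Suppose $H_\theta u=Eu$ and $\|u\|=1$. Let $\mathsf X$ be multiplication by $n$. We have
$$\|(H_\theta-H')g\|\le C\xi\|\mathsf Xg\|.$$

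Choose a circle around $E$ whose radius and distance from $\sigma(H')$ are both comparable to $\ell_0$. Let $P$ be its Riesz projection. The vector $g_1=(H'-E)^{-1}(1-P)\delta_0$ satisfies $\|\mathsf Xg_1\|\lesssim1$. Thus
$$|\langle u,(1-P)\delta_0\rangle|=|\langle u,(H'-H_\theta)g_1\rangle|\lesssim\xi.\tag{8.1}$$

If $P\ne0$, take $E'\in I'$ and put $W=(H'-E')P$. Then $\|W\|\lesssim\rho$. By the Combes–Thomas estimate, $e^{\tau\mathsf X}We^{-\tau\mathsf X}$ is uniformly bounded for $|\Re\tau|\le c\ell_0$. The three-lines theorem and Cauchy's estimate give $\|[\mathsf X,W]\|\lesssim\rho$.

Set $\eta=e^{-\nu q}/\Lambda$ and
$$g=\eta(H'-E-i\eta)^{-1}P\delta_0=\eta(W+E'-E-i\eta)^{-1}P\delta_0 .$$
By Section 8.1, $\|g\|^2\le Cq(\Lambda\eta)^{1/2}\to0$. The commutator bound gives $\|\mathsf Xg\|\lesssim1+\rho/\eta$.

Now pair the identity
$$(H_\theta-E-i\eta)g=\eta P\delta_0+(H_\theta-H')g$$
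with $u$. We obtain
$$|\langle u,P\delta_0\rangle|\le\|g\|+C\xi\eta^{-1}\|\mathsf Xg\|\le o(1)+e^{-((b'-L_0)/k-C_k\nu)q}.$$
For small $\nu$ this tends to zero. With (8.1), it gives $u_0=0$. The same argument gives $u_1=0$. Hence $u=0$, a contradiction. ∎

## References

[A1] A. Avila, Global theory of one-frequency Schrödinger operators, *Acta Math.* 215 (2015).

[A2] A. Avila, Almost reducibility and absolute continuity I, arXiv:1006.0704.

[AJS] A. Avila, S. Jitomirskaya, C. Sadel, Complex one-frequency cocycles, *J. Eur. Math. Soc.* 16 (2014).

[AYZ1] A. Avila, J. You, Q. Zhou, Sharp phase transitions for the almost Mathieu operator, *Duke Math. J.* 166 (2017).

[AYZ2] A. Avila, J. You, Q. Zhou, Dry Ten Martini problem in the non-critical case, preprint (2023).

[BG] J. Bourgain, M. Goldstein, On nonperturbative localization with quasi-periodic potential, *Ann. of Math.* 152 (2000).

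[DF] D. Damanik, J. Fillman, *One-Dimensional Ergodic Schrödinger Operators I*, American Mathematical Society, 2022.

[GJ1] L. Ge, S. Jitomirskaya, Intrinsic symplectic structure and sharp arithmetic universality, arXiv:2407.08866.

[GJ2] L. Ge, S. Jitomirskaya, Supercritical Anderson localization for Diophantine frequencies, arXiv:2612.25132.

[GJY] L. Ge, S. Jitomirskaya, J. You, The supercritical Ten Martini problem, arXiv:2611.13068.

[GJYZ] L. Ge, S. Jitomirskaya, J. You, Q. Zhou, Multiplicative Jensen's formula and quantitative global theory of one-frequency Schrödinger operators, preprint (2023).

[H] R. Han, Sharp localization on the first supercritical stratum for Liouville frequencies, arXiv:2405.07810.

[HY] X. Hou, J. You, Almost reducibility and non-perturbative reducibility of quasi-periodic linear systems, *Invent. Math.* 190 (2012).

[IM] *Invariant metrics and almost reducibility of analytic matrix cocycles*, arXiv:2612.42696.

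[JL] S. Jitomirskaya, W. Liu, Universal hierarchical structure of quasiperiodic eigenfunctions, *Ann. of Math.* 187 (2018).

[LS] Y. Last, B. Simon, Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schrödinger operators, *Invent. Math.* 135 (1999).

[LWWZ] X. Li, D. Wang, Z. Wang, Q. Zhou, Acceleration and gap collapse: effective dispersion in quasiperiodic Schrödinger operators, arXiv:2611.35528.

[LWX] J. Liang, Y. Wang, J. Xu, Positive-measure acceleration strata for prevalent perturbations of N-fold pullbacks of supercritical almost Mathieu potentials, arXiv:2610.05243.

[LWYZ] X. Li, Z. Wang, J. You, Q. Zhou, Transfer operators, canonical center dynamics, and spectral applications for long-range operators, arXiv:2606.29154.

[P] J. Puig, Cantor spectrum for the almost Mathieu operator, *Comm. Math. Phys.* 244 (2004).

[WM] N. Wiener, P. Masani, The prediction theory of multivariate stochastic processes I, *Acta Math.* 98 (1957).
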